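\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fd}{\mathfrak d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Alt}{Alt}

\begin{document}

\title{Affine lines in reductive groups: knotting in rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Any two closed affine lines in a connected complex reductive group are known to differ by an automorphism of the underlying variety, except possibly when the semisimple rank is one.
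We show that this exception does occur: $\SL_2(\CC)$, $\PSL_2(\CC)$, and every other quotient of $\SL_2(\CC)$ by a finite subgroup contain uncountably many pairwise inequivalent lines.
This answers a question of Blanc and van Santen.
The obstruction is a one-loop configuration space integral, evaluated on a torus in a parameter space of lines.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A \emph{line} in a complex affine variety is a closed subvariety isomorphic to $\CC$.
Two lines are \emph{equivalent} if an algebraic automorphism of the variety carries one onto the other.
The variety underlying an algebraic group usually has so many automorphisms that all of its lines are equivalent.
Feller and van Santen \cite{FvS} proved this for every connected affine algebraic group whose underlying variety is not the product of a torus with $\CC^3$, $\SL_2$, or $\PSL_2$.
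In this paper we settle the two semisimple cases, where the answer turns out to be the opposite one.

The invariant that we use takes some time to define, so we begin with its consequences.

\subsection*{Lines in $\SL_2$ and its quotients}

Stampfli \cite{St} showed that all lines in $\SL_n$ are equivalent for $n\geq 3$, and that any two lines in $\SL_2$ differ by a \emph{holomorphic} automorphism.
Blanc and van Santen \cite{BvS} found inequivalent planes in $\SL_2$, and inequivalent lines over the real numbers, where knot theory is available as in Shastri's work \cite{Sh}.
In the introduction of \cite{BvS} they raise the question whether all complex lines in $\SL_2$ are algebraically equivalent.

\begin{thm*}
For every finite subgroup $\Gamma\subset\SL_2(\CC)$, including the trivial one, the variety $\SL_2(\CC)/\Gamma$ contains uncountably many pairwise inequivalent lines.
\end{thm*}

By Stampfli's theorem, the lines that we find in $\SL_2$ can all be straightened holomorphically.
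Their knotting is purely algebraic.

\subsection*{Lines in reductive groups}

Together with \cite{FvS}, this gives a complete answer for reductive groups.

\begin{thm*}
A connected complex reductive group contains two inequivalent lines if and only if its semisimple rank is one.
\end{thm*}

\subsection*{The method and earlier work}

A line in a threefold has real codimension four, so classical knot invariants do not apply to it.
A \emph{family} of lines, however, is a family of surfaces in a real six-manifold, and such a family has characteristic numbers.
If all lines were equivalent, these numbers would vanish over some Zariski open subset of any parameter space.
We construct a parameter space in which every nonempty Zariski open subset contains a torus with a nonzero number.
This way of using a general point goes back to Mumford's theorem on zero-cycles \cite{Mu}.

Our number is built from wheel integrals like those of Bott \cite{Bo} and Cattaneo--Rossi \cite{CR}, which Sakai and Watanabe \cite{SW} developed for families of knots in Euclidean space.
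The main difficulty is that $H^3(\SL_2)\neq0$.
The propagator is therefore not closed, and neither are the wheel integrals.
We allow the wheels two noncommuting kinds of spokes, one for the line and one for the class in $H^3$, and identify the failure of closedness with a noncommutative divergence.
A symmetry of the tetrahedron then produces combinations of wheels that are insensitive to divergences.

We borrow several techniques.
The compactifications are those of \cite{AS,BT}, the vanishing arguments for hidden faces follow \cite{Ko,BT}, and the boundary is treated by image charges as in \cite{CMR}.
The sums over trees and wheels have the shape of the effective action of BF theory \cite{Mn}.
The divergence is a variant of the one in \cite{AT}, and localization by alternating sums is in the spirit of \cite{AF,KT}.

For recent work on lines in $\CC^3$ by motivic methods, see \cite{WW,FD}.
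For inequivalent embeddings of non-rational curves in $\CC^3$, see \cite{ZC}.

\subsection*{Scope and further questions}

We do not treat $\CC^3$.
Our family of lines is explicit, but the proof does not single out a particular inequivalent pair.
It uses the uncountability of $\CC$, and it leaves open whether inequivalent lines in $\SL_2$ exist over $\overline{\mathbb Q}$.

\subsection*{Notations and conventions}

Write $Y=\SL_2(\CC)/\Gamma$.
After conjugation we may assume $\Gamma\subset \mathrm{SU}(2)$.
Automorphisms of $Y$ lift to algebraic automorphisms of the universal cover $\SL_2$.
The function $\rho(x)=\sum|x_{ij}|^2$ descends to $Y$, and its only critical value is $2$.
For $c>2$, the compact manifold $M_c=\{\rho\le c\}$ is a deformation retract of $Y$ and has the real cohomology of $S^3$.
We put $n=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$.

An object over a base $B$ is \emph{constant} if it is pulled back from a point.
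Integrals over a bundle are fiber integrals, and Koszul signs are determined by form degree.

\section{Definitions and examples}

We first describe the families to which our invariant applies, and then the algebra in which it takes values.

\subsection{Knot bundles}

\begin{dfn}
A \emph{knot bundle} over a compact manifold $B$ consists of
\begin{itemize}
\item an oriented smooth bundle $M\to B$ with fiber diffeomorphic to $M_c$,
\item a neat subbundle $F\colon N\hookrightarrow M$ of oriented $2$-discs, and
\item a section $o$ of the interior of $N$.
\end{itemize}
We also fix smooth structures on the fiberwise doubles $\widehat N\subset\widehat M$ for which the reflection $x\mapsto\bar x$ is smooth.
The bundle is \emph{anchored} if $M=B\times M_c$, $o=1$, and the tangent plane of $N$ at $o$ is $\CC n$.
\end{dfn}

Our bundles will be regular sublevel sets $\{h\le c\}$, whose doubles are the hypersurfaces $\{h+v^2=c\}$ with $v\in\RR$.

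\begin{example}\label{ex:poly}
Let $f_b\colon\CC\to Y$, for $b\in B$, be closed embeddings given by matrix polynomials of the same exact degree, with $f_b(0)=1$ and $f_b'(0)=n$.
Outside a fixed disc, $\rho\circ f_b$ has positive radial derivative.
Call $c>2$ \emph{admissible} if it exceeds all critical values of all $\rho\circ f_b$.
For such $c$, the discs $f_b(\CC)\cap M_c$ form an anchored bundle.
Different admissible values give homotopic anchored bundles, once the manifolds $M_c$ are identified by diffeomorphisms that are the identity near $1$.
\end{example}

\subsection{Cyclic words}

Let $U=\RR\langle a,m\rangle$, and let $\fL\subset U$ be the free Lie algebra on $a,m$.
The \emph{depth} of a word is the number of letters $m$, and its \emph{degree} is the number of letters $a$.
\emph{Words of depth at least four are set to zero throughout.}
Let $\dagger$ be the anti-automorphism with $a^\dagger=-a$ and $m^\dagger=-m$, so that $v^\dagger=-v$ for $v\in\fL$.

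\begin{dfn}
Let $C=C_0\oplus\dots\oplus C_3$ be the quotient of $U$, graded by depth, by the span of
\begin{enumerate}
\item all commutators,
\item all elements $x+x^\dagger$, and
\item all products of at most four elements of $\fL$.
\end{enumerate}
We write $\tr\colon U\to C$ for the projection.
\end{dfn}

Let $\fd=\fd_1\oplus\fd_2\oplus\fd_3$ be the nilpotent Lie algebra of derivations $X$ such that $Xm=0$ and $Xa\in\fL$ has positive depth.
It acts on $C$.
For $x\in U$ without constant term, define $\partial x$ by $x=(\partial x)a+x'm$, and put
\[
\dv X=\tr\partial(Xa).
\]
The identity $\partial(Xx)=X\partial x+(\partial x)\,\partial(Xa)$ gives $\dv[X,X']=X\dv X'-X'\dv X$.
Hence $\xi\mapsto X\xi+\dv X$ defines an affine action of $\fd$ on $C$.
It integrates to an action $\xi\mapsto g\cdot\xi$ of $\exp\fd$, which does not change the component $\xi_0$.

\begin{prp}\label{prp:div}
The map $\dv\colon\fd_k\to C_k$ is onto for $k=1,2$. It is not onto for $k=3$.
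\end{prp}

\begin{proof}
Encode $a^{i_0}ma^{i_1}\cdots ma^{i_k}$ by the monomial $y_0^{i_0}\cdots y_k^{i_k}$.
Dividing by commutators amounts to setting $y_0=y_k$ and identifying cyclic permutations of $y_1,\dots,y_k$.
In degree $j$, relation (2) then says that reversing the order of the variables acts as $(-1)^{j+k+1}$.

A Lie element $v$ of depth $k\geq 1$ is a Lie polynomial in the elements $\ad_a^im$.
Its polynomial $V$ is therefore invariant under simultaneous translation of the variables.
The polynomial of $[a,v]$ is $(y_0-y_k)V$, so the derivation $a\mapsto[a,v]$ has divergence
\begin{equation}\label{eq:div}
-V(y_k,y_1,\dots,y_{k-1},0).
\end{equation}
For $k=1$ we obtain every power of $y_1$.

For $k=2$, only odd degrees survive in $C_2$.
Here $V=h(y_0-y_1,y_1-y_2)$, where $h$ is an arbitrary antisymmetric polynomial.
In the coordinates $(x_1,x_2)=(y_2-y_1,y_1)$, the cokernel is thus a quotient of the coinvariants of the two involutions
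\[
(x_1,x_2)\mapsto(x_2,x_1),\qquad (x_1,x_2)\mapsto(-x_1,x_1+x_2).
\]
The cube of their product is $-1$, so there are no coinvariants of odd degree.

Now let $k=3$ and let $j$ be odd.
Regard a polynomial in $y_1,y_2,y_3$ as a translation-invariant polynomial in $y_1,\dots,y_4$, and let $\Alt$ denote antisymmetrization over $S_4$.
In degree $j$, the map $\Alt$ respects relations (1) and (2).
Its image consists of the Vandermonde determinant times the polynomials of degree $j-6$ in three basic invariants of degrees $2,3,4$.
The dimension of the image therefore grows quadratically with $j$.

If $v$ has degree $j$, the equation $v^\dagger=-v$ says that $V$ changes sign when its four arguments are reversed.
So $V(y_3,y_1,y_2,y_4)$ changes sign under the even permutation $(12)(34)$, and $\Alt$ kills \eqref{eq:div}.

The remaining divergences and relations span a space of dimension $O(j)$.
Indeed, by Witt's formula the Lie elements of depth three and degree $j$ form a space of dimension $(j+1)(j+2)/6+O(1)$.
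Since $\ad_a$ is injective on it, the elements $[a,v]$ have codimension $O(j)$ in degree $j+1$.
Moreover, the polynomials coming from relation (3) are killed by $(\partial_{y_1}+\partial_{y_2}+\partial_{y_3})^4$, whose kernel in degree $j$ has dimension $O(j)$.
Thus the cokernel is nonzero for large odd $j$.
\end{proof}

We fix a linear form $\lambda\colon C_3\to\RR$ that vanishes on $\dv\fd_3$, and exponents $j_1,j_2,j_3$ with
\begin{equation}\label{eq:lambda}
\lambda\bigl(\tr(a^{j_1}m\,a^{j_2}m\,a^{j_3}m)\bigr)\neq0 .
\end{equation}

\begin{lmm}\label{lmm:Lambda}
There is an $\exp\fd$-invariant polynomial on $C_1\oplus C_2\oplus C_3$ of the form
\[
\Lambda(\xi)=\lambda(\xi_3)+\Lambda'(\xi_1,\xi_2),
\]
where $\Lambda'$ is homogeneous of total depth three.
\end{lmm}

\begin{proof}
Choose linear right inverses $R_1,R_2$ of $\dv$ in depths one and two.
Put $\xi'=\exp(-R_1\xi_1)\cdot\xi$ and $\xi''=\exp(-R_2\xi'_2)\cdot\xi'$.
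Then $\xi''\in C_3$, and $\Lambda(\xi)=\lambda(\xi'')$ has the stated form.

For invariance, it suffices to show that $\lambda$ agrees on two points of $C_3$ in the same orbit.
Suppose that $e^X$ carries one to the other.
The linear action on $C_3$ is trivial, so their difference is
\[
e^X\cdot0=\frac{e^X-1}{X}\dv X.
\]
The operator $(e^X-1)/X$ is invertible and is the identity on $C_3$.
Hence the difference equals $\dv X$, which must then lie in $\dv\fd_3$.
\end{proof}

The invariance is a polynomial identity, so it also holds with even differential forms as coefficients.

\section{The wheel number}

In this section we attach differential forms on the base to a knot bundle.
They depend on a system of propagators, defined below.

\begin{thm}\label{thm:master}
A system of propagators on a knot bundle over $B$ determines an odd form $D\in\Omega(B)\otimes\fd$ and an even form $\tau\in\Omega^{>0}(B)\otimes C$, compatible with pullback, such that
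\begin{equation}\label{eq:master}
(d+D)^2=0,\qquad d\tau+D\tau+\dv D=0 .
\end{equation}
If the bundle is anchored and the ambient part of the system is constant, then $\tau_0=0$.
\end{thm}

\subsection{Integral kernels}

Call a form on a double \emph{symmetric} or \emph{antisymmetric} according to its behavior under the reflection.
By a \emph{kernel} on a double we mean a smooth form on the fiberwise real blow-up of the diagonal in its square, subject to two conditions.
It changes sign when both points are reflected, and its restriction to the boundary sphere bundle is invariant under the antipodal map.

\begin{dfn}
The \emph{ambient part} of a system of propagators consists of the following.
\begin{enumerate}
\item Closed forms $\alpha,\beta,\mu$ on $\widehat M$, of degrees $3,3,6$.
Here $\alpha$ is symmetric, $\beta$ and $\mu$ are antisymmetric, $o^*\alpha=0$, and $\int_M\beta\alpha=1$.
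\item A kernel $\theta_0$ of degree $5$ that satisfies, as a current,
\[
d\theta_0=\delta_{\rm diag}-\tfrac12\bigl(\mu(x)+\mu(y)+\alpha(x)\beta(y)+\alpha(y)\beta(x)\bigr).
\]
\end{enumerate}
Let $e\in\Omega^4(N)$ be the integral of $\theta_0$ over the circles of directions tangent to $N$.
We require $o^*e=0$.

The \emph{disc part} consists of a closed antisymmetric $2$-form $\nu$ on $\widehat N$, a kernel $\eta_0$ of degree $1$ with $d\eta_0=\delta_{\rm diag}-\frac12(\nu(s)+\nu(t))$, and a symmetric $2$-form $\gamma$ with $d\gamma=F^*\alpha$ and $o^*\gamma=0$.
\end{dfn}

From these we form the propagator on $M$:
\[
\theta_1(x,y)=\theta_0(x,y)-\theta_0(x,\bar y),\qquad \theta(x,y)=\theta_1(x,y)-\theta_1(o,y).
\]
The same formulas produce $\eta$ from $\eta_0$.
We call $y$ the \emph{source} and $x$ the \emph{target}.
Both propagators pull back to zero when the source is on the boundary or the target is at $o$.
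Let $G$ and $H$ be the odd operators with kernels $\theta$ and $\eta$, and put $\pi\psi=\int_M\beta\psi$.
On smooth symmetric forms,
\begin{equation}\label{eq:homotopy}
dG+Gd=1-o^*-\alpha\pi,\qquad dH+Hd=1-o^* .
\end{equation}

\begin{lmm}\label{lmm:extend}
Constant ambient parts exist on anchored bundles and on constant bundles.
Disc parts always exist, and over a cylinder $T\times[0,1]$ they may be prescribed at both ends.

Suppose that a knot bundle over $T\times[0,1]$ is constant over $T\times 0$ and anchored over $T\times1$.
Choose constant ambient parts at the ends, whose forms $\alpha$ have the same class on the fibers.
Suppose also that the vertical tangent bundle of $M$ along $o$ has a frame such that
\begin{itemize}
\item the tangent plane of $N$ is constant in this frame, and
\item at each end, the frame differs from a constant one by a map that factors through a $2$-torus.
\end{itemize}
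Then there is an ambient part whose forms $\alpha,\beta,\theta$ restrict to the chosen ones.
\end{lmm}

\begin{proof}
The antipodal map acts trivially on the real cohomology of the sphere bundle of an oriented vector bundle of even rank.
So the antipodal condition does not change de Rham cohomology, and we impose it on all forms below.
The reflection conditions are imposed by averaging.

A kernel with the required differential exists exactly when the smooth term represents the class of the diagonal.
Two such kernels differ by an exact form plus a closed form pulled back from the square of the double.
The K\"unneth formula now gives constant ambient parts, for which $o^*e$ is a constant form of positive degree and hence zero.
For $\widehat N$, the Leray--Hirsch theorem shows that the class of $\nu$ is determined, and that there is no sign-changing class of degree one on the square.
Also $H^*(N,o)=0$.
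This proves the assertions about disc parts.

For the last assertion, the forms $\alpha$ at the two ends are cohomologous relative to $o$, since $H^3(T\times M_c,T\times o)=H^3(M_c)$.
The class of $\beta$ is determined by that of $\alpha$, and the class of $\mu$ in $H^6(M,\partial M)$ is dual to $o$.
So $\alpha,\beta,\mu$ extend over the cylinder.

Extend $\theta_0$ from $T\times1$.
After adding an exact form, its value on $T\times0$ differs from the chosen one by a closed sign-changing $5$-form on $T\times\widehat M_c\times\widehat M_c$.
By the K\"unneth formula we may take this form to be $\omega\,\beta(x)+\omega'\beta(y)$, with $\omega,\omega'\in\Omega^2(T)$.
Such a term does not affect $\theta$.

It remains to arrange $o^*e=0$.
Use the frame to choose a constant $2$-disc in the sphere over $o$, bounded by the circle tangent to $N$.
Let $\zeta$ be the integral of $\theta_0$ over this disc.
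On the sphere bundle over $o$, the form $d\theta_0$ is pulled back from the base, so $o^*e=\pm d\zeta$.
At each end $\zeta$ is a $3$-form pulled back from a $2$-torus, and so it vanishes there.
Choose a kernel $\psi$ of degree one that restricts to the normalized angle form on the tangent circles over $o$.
Adding $\pm d(\zeta\psi)$ to $\theta_0$ makes $o^*e$ zero without changing the ends.
\end{proof}

\subsection{Trees and wheels}

Write $F_*$ for pushforward of forms as currents, and omit $F^*$ where restriction to $N$ is understood.
Define $\fL$-valued series recursively by
\begin{equation}\label{eq:rec}
A=\alpha a+GJ,\qquad J=F_*\phi-\tfrac12[A,A],\qquad \phi=m-H[A,\phi].
\end{equation}
Thus $A$ is odd and lives on $M$, while $\phi$ is even and lives on $N$.
Set
\[
W=-\pi J,\qquad Da=W,\qquad Dm=0.
\]
Let $\epsilon$ be an odd symbol.
For $U$-valued forms $\psi$ on $M$ and $\chi$ on $N$, define odd operators
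\[
K(\psi+\epsilon\chi)=G\psi-\epsilon H\chi,\qquad
Q(\psi+\epsilon\chi)=A\psi-F_*\chi+\epsilon(\phi\psi-A\chi),
\]
and put
\begin{equation}\label{eq:wheel}
\tau^\circ=\Str\log(1+KQ).
\end{equation}
The supertrace closes up a composite of kernels, integrates, and applies $\tr$, with a minus sign for the $\epsilon$-summand.

These formulas abbreviate sums of graph integrals.
Each graph has a \emph{weight} in $\fL$ or $C$, and finitely many graphs contribute in each word length.
Edges point from source to target.
An \emph{$M$-input} of a vertex is an incoming $\theta$-edge or a factor $\alpha a$.
An \emph{$N$-input} is an incoming $\eta$-edge or a letter $m$.
There are three types of vertex:
\begin{itemize}
\item a \emph{white} vertex lies in $M$, has two $M$-inputs, and emits a $\theta$-edge;
\item an \emph{entry} lies in $N$, has one input of each kind, and emits an $\eta$-edge;
\item an \emph{exit} lies in $N$, has one $N$-input, and emits a $\theta$-edge.
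\end{itemize}
Entries and exits are called \emph{black}.
The graphs in $W$ are trees whose root carries $\beta$ in place of an outgoing $\theta$-edge.
The graphs in $\tau^\circ$ are \emph{wheels}: they consist of a directed cycle with trees flowing into it.

We omit graphs of weight zero.
The weight of a wheel is $\tr(v_1\cdots v_k)$, where each $v_i\in\fL$ is either $a$ or has positive depth.
By relation (3) we have $k\geq5$, and the total depth is at most three. Hence
\begin{equation}\label{eq:two}
\text{every cycle has at least five vertices, and two of them carry $\alpha$.}
\end{equation}
In particular there are no self-loops or double edges.

We integrate over the standard compactified configuration space \cite{AS,BT,CMR}.
It is obtained by successively blowing up the loci where a set $S$ of vertices collides at a point of $\partial M$, at $o$, or at another interior point.
It is a bundle of compact manifolds with corners, to which the integrands extend smoothly.
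Its faces of codimension one correspond to these loci.

\begin{lmm}\label{lmm:stokes}
The differential of each graph integral is computed by the Leibniz rule and the formal identities
\[
dG+Gd=1-\alpha\pi,\qquad dH+Hd=1,\qquad F^*F_*=\pm e,
\]
where the last sign is universal.
\end{lmm}

\begin{proof}
Apply Stokes' theorem.
The term $\alpha\pi$ comes from $d\theta=-\alpha(x)\beta(y)$.
The other terms come from the interior faces where the two ends of one edge collide.
The fiber of such a face is the full sphere of directions for that edge, unless it is a $\theta$-edge with two black ends.
In that case the fiber is the tangent circle, and we obtain $e$.
We show that every other face contributes zero.

If $S$ contains a whole cycle, then by \eqref{eq:two} the integrand contains the square of the odd form $\alpha$ at one point, and it vanishes.
Assume from now on that $S$ contains no cycle.

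\emph{Collisions at the boundary.}
Follow outgoing edges from a vertex of $S$.
We reach either a root in $S$ or an edge that leaves $S$.
The corresponding factor $\beta$, $\theta$, or $\eta$ vanishes on the face.

\emph{Collisions at $o$.}
The integrand vanishes if a vertex of $S$ carries $\alpha$ or receives an edge from outside $S$.
Otherwise, the subtree above each vertex of $S$ involves only the letter $m$.
Since $[m,m]=0$, every vertex of $S$ is an exit with input $m$.
If there is one such vertex, the fiber integral is a multiple of $o^*e=0$.
If there are several, the integrand is independent of the ratios of their distances to $o$, and the fiber integral is again zero.

\emph{Other collisions.}
The fiber is the space of configurations of $S$ in a tangent space, with the black vertices in the plane tangent to $N$, modulo translation and scaling.
Only edges inside $S$ vary along it.

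If the subgraph on $S$ is disconnected, we can translate one component without changing the integrand, so the fiber integral is zero.
We may therefore assume that it is a tree with at least three vertices.
If a leaf is white, or if a leaf and its neighbor are both black, we can slide the leaf along its edge, with the same conclusion.

In the remaining case, take the end of a longest path in the tree and let $y$ be its neighbor, which is white.
If $y$ has exactly two neighbors $x_1,x_2$ in $S$, use the involution $y\mapsto x_1+x_2-y$.
Otherwise $y$ is adjacent to two black leaves, and we use the involution that exchanges them.
Either involution preserves orientation, because each vertex moves in an even-dimensional space.
It also exchanges two odd factors of the integrand, by antipodal invariance in the first case.
So the integral is its own negative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:master}]
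Put $\nabla=d+D$. We compute with the rules of Lemma \ref{lmm:stokes}.

\emph{Trees.}
Let $R=\nabla A-J$ and $R'=\nabla\phi+[A,\phi]$.
Since $\nabla(\alpha a)=-\alpha W=\alpha\pi J$, the recursion \eqref{eq:rec} gives
\[
R=-G\nabla J,\qquad R'=H\nabla[A,\phi].
\]
The Jacobi identity and $e[\phi,\phi]=0$ give
\[
\nabla J=F_*R'-[R,A],\qquad \nabla[A,\phi]=[R,\phi]-[A,R'].
\]
Induction on word length shows that $R'=R=0$.
Hence $\nabla J=0$ and $\nabla^2a=\nabla W=0$, which proves $\nabla^2=0$.

\emph{Wheels.}
The equations $R=R'=0$ read $\nabla A+A^2=F_*\phi$ and $\nabla\phi+A\phi-\phi A=0$.
Expanding $(\nabla+Q)^2$ on each of the two summands, one finds that they imply $(\nabla+Q)^2=0$.
Write $\Pi=\alpha\pi$, with $\pi$ extended by zero on the $\epsilon$-summand. Then
\[
[\nabla,KQ]=(1-\Pi)Q+KQ^2=(1+KQ)Q-\Pi Q .
\]
The term $\Str Q$, like every term with a short cycle, has weight zero in $C$.
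Cyclicity therefore yields
\begin{equation}\label{eq:dtau}
\nabla\tau^\circ=-\tr\bigl(\pi Q(1+KQ)^{-1}\alpha\bigr).
\end{equation}

To identify the right side, extend $\fL$ by an abelian ideal $Uu$ on which it acts by left multiplication, and substitute $a+u$ for $a$.
This changes $v\in\fL$ by $(\partial v)u$.
Let $\psi u$ and $\chi u$ be the changes in $A$ and $\phi$, and put $\Psi=\psi+\epsilon\chi$.
Linearizing \eqref{eq:rec} gives $\Psi=\alpha-KQ\Psi$ and $\partial W=\pi Q\Psi$.
Thus \eqref{eq:dtau} says that $\nabla\tau^\circ=-\dv D$.

\emph{Depth zero.}
The form $\tau^\circ_0$ is a sum over cycles in which every vertex carries $\alpha$.
These lie either entirely in $M$ or entirely in $N$.
Form the sum over the cycles in $N$ on the base $B\times[0,1]$, with $F^*\alpha$ replaced by $d(r\gamma)$, where $r\in[0,1]$.
This sum is closed by the proof of Lemma \ref{lmm:stokes}, since contracting an edge produces the square of an odd form.
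Integrating over $r$ gives a form $\sigma\in\Omega(B)\otimes C_0$ such that $d\sigma$ is the contribution of the cycles in $N$ to $\tau_0^\circ$.

Set $\tau=\tau^\circ-\nabla\sigma$.
Equation \eqref{eq:master} holds, and $\tau_0$ involves only the ambient part of the system.
If that part is constant, then $\tau_0$ is a constant form of positive degree, and so it is zero.
\end{proof}

\subsection{The invariant}

Fix a constant ambient part on $M_c$.
For an anchored bundle we have $\tau_0=0$.
By \eqref{eq:master} and the invariance of $\Lambda$, the form $\Lambda(\tau)$ is closed.

\begin{dfn}
The \emph{wheel number} of an anchored bundle over a closed oriented manifold $T$ is
\[
I(T)=\int_T\Lambda(\tau).
\]
\end{dfn}

By Lemma \ref{lmm:extend} and Stokes' theorem, $I(T)$ is independent of the disc part and is a bordism invariant of anchored bundles.
On passing to a finite cover of $T$, it is multiplied by the degree.

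\section{Equivalent lines have wheel number zero}

By a \emph{family of lines} we mean an algebraic family of closed embeddings $f_z\colon\CC\to Y$, normalized as in Example \ref{ex:poly}, over a smooth irreducible variety $Z$.

\begin{thm}\label{thm:zero}
Suppose that the lines $f_z(\CC)$ lie in countably many equivalence classes.
Then there is a nonempty Zariski open $Z_0\subset Z$ such that $I(T)=0$ for every closed connected oriented submanifold $T\subset Z_0$.
This holds for every admissible $c$ and every constant ambient part.
\end{thm}

Automorphisms of $Y$ do not preserve $M_c$, so we need uniform control at infinity.
The following lemma provides it after shrinking the base.

\begin{lmm}\label{lmm:tame}
Let $V$ be a smooth affine variety, and let $Z$ be smooth and irreducible.
Let $h_0,h_1\colon Z\times V\to\CC^4$ define closed embeddings $Z\times V\to Z\times\CC^4$.
After replacing $Z$ by a nonempty open subset, the following holds for every compact $T\subset Z$.
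The critical points of the functions
\[
(1-r)|h_0(z,\cdot)|^2+r|h_1(z,\cdot)|^2,\qquad z\in T,\quad r\in[0,1],
\]
lie in one compact subset of $V$.
\end{lmm}

\begin{proof}
By resolution of singularities and generic smoothness, we may shrink $Z$ so that $Z\times V$ is the complement of a relative simple normal crossing divisor in a smooth proper $Z$-scheme, on which both $h_k$ extend to maps to $\mathbb P^4$.
Since $h_k$ is proper over $Z$, the preimage of the hyperplane at infinity is the whole divisor.

Near a point of the divisor, choose fiber coordinates in which it is $\{x_1\cdots x_l=0\}$. Then
\[
1+|h_k|^2=u_k\prod_{i\le l}|x_i|^{-2n_{ik}},
\]
where $u_k$ is smooth and positive and $n_{ik}\geq1$.
The derivative of $\log(1+|h_k|^2)$ along the inward radial vector field of $x_1$ is $2n_{1k}+O(|x_1|)$.
Near our point it is positive for both $k$, so no convex combination has a fiberwise critical point there.
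Finitely many such neighborhoods cover the part of the divisor over $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zero}]
\emph{Spreading out.}
Fix a line $L$ and a bound on the degrees of an automorphism and its inverse, measured after lifting to $\SL_2$.
The points $z$ for which such an automorphism carries $L$ onto $f_z(\CC)$ form a constructible set.
Countably many of these sets cover $Z$, so one of them is dense.

Cut down the corresponding variety of pairs consisting of a point and an automorphism.
We obtain an open $Z_0\subset Z$, a connected finite \'etale cover $Z'\to Z_0$, and an algebraic family of automorphisms $\Phi_z$, with lifts to $\SL_2$, such that $\Phi_z(L)=f_z(\CC)$ for $z\in Z'$.
Shrink $Z_0$ so that Lemma \ref{lmm:tame} applies to the inclusion in $\CC^4$ and to $\Phi_z$, both on $\SL_2$ and on a lift of $L$.

We shrink once more to control frames.
Let $\varpi=\Tr(x^{-1}dx)^3$ be the invariant holomorphic volume form.
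The variety $Y$ has no nonconstant units and $\varpi$ spans $H^3(Y;\CC)$, so $\Phi_z^*\varpi=\pm\varpi$.
Trivialize $TY|_L$ algebraically so that $TL$ and $\varpi$ are constant.
The derivative of $\Phi_z$ at $\Phi_z^{-1}(1)\in L$ is then, up to a constant, a morphism from $Z'$ to the stabilizer of a line in $\SL_3$.
A big Bruhat cell in this stabilizer retracts onto a $2$-torus.
We may assume that the morphism takes values in a translate of that cell.

\emph{A bundle over a cylinder.}
Let $T'\subset Z'$ be a component of the preimage of $T$.
We may enlarge $c$, transporting the ambient part as in Example \ref{ex:poly}.
For large $c$, Lemma \ref{lmm:tame} and Ehresmann's theorem show that
\[
M_{z,r}=\{(1-r)\rho+r\,\rho\circ\Phi_z\le c\},\qquad N_{z,r}=L\cap M_{z,r}
\]
form a bundle pair over $T'\times[0,1]$.
Identify $L$ with $\CC$, and let $o$ move along the segment from $0$ to $\Phi_z^{-1}(1)$.
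This knot bundle is constant at $r=0$.
At $r=1$, the maps $\Phi_z$ identify it with the anchored bundle of the family $f_z$.
The preceding paragraph supplies a frame as required in Lemma \ref{lmm:extend}.
Hence there is a system of propagators for which $D=\tau=0$ at $r=0$ and which computes $I(T')$ at $r=1$.

\emph{Parallel transport.}
Solve an ordinary differential equation in $r$ to find
\[
g\in\exp\bigl(\Omega^{\rm even}(T'\times[0,1])\otimes\fd\bigr),\qquad g|_{r=0}=1,
\]
such that $g^{-1}(d+D)g-d$ has no $dr$-component.
The iteration terminates because $\fd$ is nilpotent.
By flatness, $g^{-1}(d+D)g-d$ is independent of $r$, and so it is zero.
The second equation in \eqref{eq:master} now says that $\xi=g^{-1}\cdot\tau$ is closed.

Since $\xi$ vanishes at $r=0$, it is exact at $r=1$.
At that end we also have $\xi_0=\tau_0=0$, and so $\Lambda(\tau)=\Lambda(\xi)$.
A polynomial without constant term in exact forms is exact.
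Thus $I(T')=0$, and hence $I(T)=0$.
\end{proof}

\section{The wheel number does not vanish}

We now show that the conclusion of Theorem \ref{thm:zero} fails for a suitable family.

\begin{thm}\label{thm:nonzero}
There is a family of lines in $Y$ such that every nonempty Zariski open subset of its base contains a compact torus $T$ with $I(T)\neq0$, for a suitable admissible $c$ and constant ambient part.
\end{thm}

The lines will be close to curves with three nodes.
Three parameters $z_i$ open the nodes, and three parameters $w_i$ braid their preimages.
Further parameters $u$ make the loops of the nodal curve sweep out the class in $H_3(Y)$.

\subsection{The family}

Indices $i$ are taken modulo $3$.
Choose distinct nonzero numbers $s_1,s_2,s_3$, and put
\[
t_i=s_{i+1}+w_i,\qquad P(t)=t^2\prod_i(t-s_i)(t-t_i).
\]
Call the six points $s_i,t_i$ \emph{marked}.
Let $\ell_i$ be the polynomial of degree less than $8$ that equals $1$ at $s_i$, vanishes at the other marked points, and is divisible by $t^2$.
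Let $k_0$ be the polynomial of degree less than $8$ with $k_0(t)=t+O(t^2)$ and $k_0(s_i)=k_0(t_i)=i$ for $i=1,2,3$.
All coefficients are rational in $w$.

Let $E\colon\CC^5\to\SL_2$ be the map
\[
E(x)=e^{x_1n}e^{x_2n^\top}e^{x_3n}e^{x_4n^\top}e^{x_5n'},
\]
where $n'$ is nilpotent and $n,n^\top,n'$ span $\mathfrak{sl}_2$.
Its differential is onto at $0$ and has rank at least two everywhere.
All of its fibers have codimension three.
To see this, note that the product of the first three factors is injective where its lower left entry is nonzero, and has one-dimensional fibers elsewhere.
For a given value of $E$ and of $x_5$, that entry vanishes for at most one $x_4$.

Write $\mathrm{diag}(u,u^{-1})$ as a product of elementary matrices over $\CC[u^{\pm1}]$, and multiply all their off-diagonal entries by $x$.
This gives a polynomial path $h_u(x)$ with $h_u(0)=1$ and $h_u(1)=\mathrm{diag}(u,u^{-1})$.
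The \emph{Steinberg loop}
\[
\Sigma(u,u';x)=h_u(x)\,h_{u'}(x)\,h_{uu'}(x)^{-1}
\]
equals $1$ at $x=0$ and at $x=1$.

With $j_1,j_2,j_3$ as in \eqref{eq:lambda} and $v_0,v_1\in\CC^5$, set
\begin{align*}
q(t)&=E\bigl(P(t)(v_0+v_1t)\bigr)\prod_{i=1}^3\prod_{l=1}^{j_i}\Sigma\bigl(u_{il},u'_{il};\ell_i(t)\bigr),\\
g(t)&=q(t)\exp\bigl((k_0(t)+t^dP(t))\,n\bigr),\\
f(t)&=g(t)\exp\Bigl(\sum_i z_i\ell_i(t)\,n\Bigr).
\end{align*}
Here $d$ is a fixed integer larger than the degree of $q$.
With this choice, the leading term of $f$ is independent of $z$.
We have $f(0)=1$, $f'(0)=n$, and
\[
f(t_i)=p_i,\qquad f(s_i)=p_ie^{z_in},\qquad\text{where } p_i=\begin{pmatrix}1&i\\0&1\end{pmatrix},\quad i=1,2,3.
\]
The points $1,p_1,p_2,p_3$ are distinct in $Y$.

\begin{lmm}\label{lmm:generic}
For general values of the parameters, $f\colon\CC\to Y$ is a closed embedding, and $g\colon\CC\to Y$ is an immersion whose only double points are $g(s_i)=g(t_i)$.
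Moreover, $g'(s_i)$, $g'(t_i)$, and $p_in$ are linearly independent.
\end{lmm}

\begin{proof}
Fix general $u,w,z$, and vary $v=(v_0,v_1)$.
The value of $P(t)(v_0+v_1t)$ at two non-roots of $P$ is arbitrary, and so is its $1$-jet at one non-root.

If $s\neq t$ are not both roots of $P$, a double point at $(s,t)$ therefore imposes three conditions on $v$, for each element of $\Gamma$.
Such pairs depend on at most two parameters.
Vanishing of the derivative at a non-root imposes at least two conditions, and non-roots depend on one parameter.
Both phenomena are thus absent for general $v$.

The values at the roots were listed above.
The derivatives at any two marked points are arbitrary, because $dE_0$ is onto.
Finally, a nonconstant polynomial map is proper.
\end{proof}

Fix a general $v$.
The maps $f$ then form a family of lines over a Zariski open subset $Z$ of the space of parameters $(u,w,z)$.

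Let $Z_0\subset Z$ be nonempty and open. It contains the locus where some nonzero polynomial does not vanish.
Recall that a nonzero polynomial has no zeros on suitable coordinate tori of arbitrarily small radii: choose radii for which its lexicographically lowest monomial dominates.

Apply this first in the variables $b=(u,w)$.
We obtain a small coordinate torus $B$ on which $g_b$ has the properties in Lemma \ref{lmm:generic}, its degree is constant, and the lowest coefficient in $z$ of our polynomial is nonzero.
There are then arbitrarily small radii $\varrho_i$ such that
\[
T=B\times\{|z_i|=\varrho_i,\ i=1,2,3\}\subset Z_0 .
\]
We will compute $I(T)$.

\subsection{A local model}

For $b\in B$ and $|z_i|\le1$, the radial derivative of $\rho\circ f$ is positive outside one disc.
So we may fix a large $c$ that is admissible independently of the $\varrho_i$, and for which $\{\rho\circ f\le c\}$ is star-shaped.

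Choose a constant ambient part for which $\alpha$ vanishes on small disjoint balls $O_i$ around the $p_i$.
For each marked point $p$, choose a small disc $\Delta_p$ centered at $p$, whose closure is mapped by $g_b$ into the corresponding $O_i$ for all $b\in B$.
Take these discs disjoint from each other and from $0$.
Let $\chi_p$ be a bump function that is supported in the interior of $\Delta_p$ and equals $1$ near $p$.

Consider a perturbation $g_b(t)\exp(h(t)n)$, where $h$ is one of
\[
\sum_i z_i\bigl((1-r)\ell_i+r\chi_{s_i}\bigr),\quad r\in[0,1],
\qquad\text{or}\qquad
\sum_i\bigl(z_i\chi_{s_i}+z_i'\chi_{t_i}\bigr).
\]
In the first case put $z'=0$.
For small $z,z'$, this perturbation is an embedding on the relevant compact disc exactly when $z_i\neq z_i'$ for all $i$.
Indeed, double points can occur only near the pairs $(s_i,t_i)$.
There, by Lemma \ref{lmm:generic} and the inverse function theorem, the double point equation has a unique small solution $(s,t,z_i)$, namely $(s_i,t_i,z_i')$.
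All bounds are uniform on the compact space $B\times[0,1]$.

The first perturbation deforms our family over $T$ to the second one with $z'=0$.
If instead $z_i'=2\varrho_i$ for some $i$, the circle $|z_i|=\varrho_i$ can be filled in, and the wheel number is zero.
Consequently
\begin{equation}\label{eq:cycle}
I(T)=\int_{B\times\prod_i(S_i^1\times S_i^0)}\Lambda(\tau),
\end{equation}
computed with the second perturbation.
Here $S^1_i=\{|z_i|=\varrho_i\}$, and $S^0_i=[0]-[2\varrho_i]$ is a zero-cycle in the variable $z_i'$.

In \eqref{eq:cycle} each marked point $p$ has its own parameter, which changes the embedding only inside $\Delta_p$.
The source disc and $F^*\alpha$ depend only on $b$, and $F^*\alpha$ vanishes on every $\Delta_p$.
We choose a disc part that depends only on $b$.
The same is then true of $\sigma$.

\subsection{Some cohomology classes}

The form $\gamma$ is closed on each $\Delta_p$, and so it defines a class $\kappa_p\in H^2(B)$.

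\begin{lmm}\label{lmm:flux}
We have $\kappa_{t_i}=0$. For a constant $c_0\ne0$,
\[
\kappa_i:=\kappa_{s_i}=c_0\sum_{l=1}^{j_i}\Bigl[\frac{d\arg u_{il}}{2\pi}\wedge\frac{d\arg u'_{il}}{2\pi}\Bigr].
\]
\end{lmm}

\begin{proof}
Primitives of $F^*\alpha$ that vanish along $o$ are unique up to exact forms.
So $\kappa_p$ is obtained by integrating $g^*\alpha$ along the segment from $0$ to $p$.
The endpoints of this path in $Y$ are constant, so we may replace $\alpha$ by a nonzero multiple of $\varpi$.

The Polyakov--Wiegmann identity
\[
(xy)^*\varpi=x^*\varpi+y^*\varpi-3\,d\Tr(x^{-1}dx\wedge dy\,y^{-1})
\]
shows that the resulting class is additive under pointwise products of paths with constant endpoints.
The first and last factors of $g$ factor through vector spaces, so they contribute zero.
The path traced by $\ell_i$ is homotopic, with fixed endpoints, to the segment from $0$ to $\ell_i(p)\in\{0,1\}$.

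It remains to show that $\Sigma^*\varpi$ has nonzero integral over $S^1\times S^1\times[0,1]$.
Apply the identity above to both sides of $\Sigma\, h_{uu'}=h_uh_{u'}$.
Each of the three paths $h$ factors through a surface and so pulls $\varpi$ back to zero.
Since $\Sigma=1$ at both ends, Stokes' theorem gives
\[
\int\Sigma^*\varpi=\pm6\int_{S^1\times S^1}\frac{du}{u}\wedge\frac{du'}{u'}\neq0.\qedhere
\]
\end{proof}

Next we sum over black vertices that carry $\alpha$.
For a formal variable $y$, let $\eta_y$ be the kernel of $H_y=(1+yH\alpha)^{-1}H$, and put $\phi_y=(1+yH\alpha)^{-1}1$.
In the graphs, $y$ acts by $\ad_a$ on trees and by left multiplication by $a$ on the cycle.

\begin{lmm}\label{lmm:chains}
The form $\phi_y$ is closed on $\Delta_p$, with class $e^{-y\kappa_p}$.
For distinct marked points $p,p'$, the form $\eta_y$ with target in $\Delta_p$ and source in $\Delta_{p'}$ is closed, with class
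\[
e^{-y\kappa_p}\,\omega_{pp'}\,e^{y\kappa_{p'}},\qquad
\omega_{pp'}=\begin{cases}[d\arg w_i/2\pi]&\text{if }\{p,p'\}=\{t_i,s_{i+1}\},\\0&\text{otherwise.}\end{cases}
\]
If both ends lie in $\Delta_p$, then $\eta_y-\eta$ is smooth and exact.
\end{lmm}

\begin{proof}
By \eqref{eq:homotopy} and $\alpha^2=0$, the operator $H_y$ is a contracting homotopy for $d+y\alpha$ on forms that vanish along $o$.
Likewise $(d+y\alpha)\phi_y=0$.
This proves closedness on the discs, where $\alpha=0$.
The form $e^{y\gamma}\phi_y$ is closed on $N$ and equals $1$ along $o$, so its class is $1$.

Let $\nu'$ be a Thom form of a section of $\Delta_{p'}$, supported close to that section.
Both $e^{y\gamma}H_y(e^{-y\gamma}\nu')$ and $H\nu'$ are primitives of $\nu'$ that vanish along $o$.
They therefore differ by an exact form.
Restriction to a disjoint section of $\Delta_p$ gives
\[
e^{y\kappa_p}[\eta_y]e^{-y\kappa_{p'}}=[\eta].
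\]
This also applies when $p=p'$, where $\eta_y-\eta$ is smooth because the intermediate vertices stay outside $\Delta_p$.

Finally, the residues of $\eta(s,t)$ and its vanishing at $s=0$ show that its class is that of $(d\arg(s-t)-d\arg t)/2\pi$.
No marked point winds around $0$, so $[\eta]=\omega_{pp'}$.
\end{proof}

\subsection{Computing the wheel number}

\begin{proof}[Proof of Theorem \ref{thm:nonzero}]
Expand the integrand of \eqref{eq:cycle}.
Each term is the integral of a possibly disconnected graph of total depth three, all of whose components have positive depth.
Tree components arise from $D\sigma$ and are accompanied by forms pulled back from $B$.

\emph{Localization.}
Call a black vertex \emph{active} if it does not carry $\alpha$.
Each letter $m$ starts an $\eta$-path that ends at an exit, so there are three exits.
Counting sources and targets of $\theta$-edges gives
\[
\#\{\text{active entries}\}+\#\{\text{white vertices without }\alpha\}+\#\{\text{roots}\}=3.
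\]
In particular there are at most six active vertices.

If no active vertex lies in $\Delta_{s_i}$, the integrand has no component along $S^1_i$.
If none lies in $\Delta_{t_i}$, the two points of $S_i^0$ cancel.
Hence only graphs with six active vertices contribute, and each disc $\Delta_p$ contains exactly one of them.
Such a graph has no roots, and all its white vertices carry $\alpha$.
Its $\theta$-edges form three paths from exits to active entries, which we call \emph{chords}.

\emph{The chords.}
Integrate out the vertices that carry $\alpha$.
A chord with $k$ white vertices becomes the kernel of $(G\alpha)^kG$ on a product $O_i\times O_{i'}$.
This kernel is closed.
Indeed, by \eqref{eq:homotopy} every term of its differential contains $\alpha^2$, or $o^*\alpha$, or the value of $\alpha$ at an endpoint.

By Lemma \ref{lmm:chains}, the factors coming from $\eta$-paths are also closed.
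We may change any factor by an exact form.
The boundary terms in Stokes' theorem vanish, because the integrand is independent of the parameter of $p$ when the vertex in $\Delta_p$ lies on $\partial\Delta_p$.

If $k>0$ or $i\neq i'$, the kernel of a chord is smooth on a product of balls, and hence exact.
So each chord is a single $\theta$-edge joining $\Delta_{s_i}$ and $\Delta_{t_i}$.
Its integral over $S^1_i\times S_i^0\times\Delta_{s_i}\times\Delta_{t_i}$ is $\pm1$.
To see this, fill in $S^1_i$ by a disc: the two branches then meet exactly once, transversally.
The sign does not depend on the direction of the chord, because the antipodal map of $S^5$ has degree one.

\emph{The cycle.}
It remains to integrate over $B$ the classes in Lemma \ref{lmm:chains}.
There are three $\eta$-paths that start at active vertices.
By Lemma \ref{lmm:flux}, the three classes $[d\arg w_i]$ can only come from these paths.
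So they join $t_i$ and $s_{i+1}$, for $i=1,2,3$.
Together with the chords they form the hexagon
\[
s_1,\ t_1,\ s_2,\ t_2,\ s_3,\ t_3,
\]
traversed in one of its two directions.
This graph is connected, so $\Lambda'$ does not contribute.

In \eqref{eq:wheel}, a cycle with three entries and three exits occurs with coefficient $\pm1/3$ once the vertices carrying $\alpha$ have been summed.
It has three placements for each direction, so each direction counts once.
A path from an entry in $\Delta_{p'}$ to an exit in $\Delta_p$, together with the $N$-input of that entry, contributes
\[
e^{-\kappa_pa}\,\omega_{pp'}\,e^{\kappa_{p'}a}\cdot e^{-\kappa_{p'}a}\,m\,e^{\kappa_{p'}a}
=\omega_{pp'}\;e^{-\kappa_pa}\,m\,e^{\kappa_{p'}a}.
\]
Put $\mathsf x=m\,e^{\kappa_2a}\,m\,e^{\kappa_3a}\,m\,e^{\kappa_1a}$.
If the entries are at the $s_i$, the weight is $\tr\mathsf x$.
If they are at the $t_i$, it is
\[
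\tr\bigl(e^{-\kappa_1a}\,m\,e^{-\kappa_3a}\,m\,e^{-\kappa_2a}\,m\bigr)=\tr(-\mathsf x^\dagger)=\tr\mathsf x .
\]

The two directions also have the same sign.
The integrand is a product of three pairs, each consisting of an $\eta$-path and the chord that precedes it.
Reversal pairs each path with its other adjacent chord.
This permutes three odd forms cyclically, which is an even permutation.

We conclude that $I(T)$ is $\pm2$ times the integral of $\lambda(\tr\mathsf x)$ over the torus of parameters $u$.
By Lemma \ref{lmm:flux}, only the term containing $\kappa_1^{j_1}\kappa_2^{j_2}\kappa_3^{j_3}$ survives. Thus
\[
I(T)=\pm\,2\,c_0^{\,j_1+j_2+j_3}\,\lambda\bigl(\tr(a^{j_1}m\,a^{j_2}m\,a^{j_3}m)\bigr),
\]
which is nonzero by \eqref{eq:lambda}.
\end{proof}

\section{Applications}

We now deduce the two theorems of the introduction.

\subsection{Quotients of $\SL_2$ contain uncountably many inequivalent lines}

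Consider the family of Theorem \ref{thm:nonzero}.
If its members lay in countably many equivalence classes, Theorem \ref{thm:zero} would give a nonempty open subset of the base in which every torus has wheel number zero.
This contradicts Theorem \ref{thm:nonzero}, and the first theorem follows. \qed

\subsection{Reductive groups}

The result passes to products with tori.

\begin{prp}\label{prp:torus}
For every $k\geq0$, the variety $(\CC^*)^k\times Y$ contains uncountably many pairwise inequivalent lines.
\end{prp}

\begin{proof}
Since $Y$ has no nonconstant units, the fibers of the projection to $(\CC^*)^k$ are the common level sets of all units.
Every automorphism permutes these fibers.
So two lines in $\{1\}\times Y$ that are equivalent in the product are already equivalent in $Y$.
\end{proof}

As a variety, a connected reductive group is the product of a torus and its derived subgroup.
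If the semisimple rank is one, the derived subgroup is $\SL_2$ or $\PSL_2$, and Proposition \ref{prp:torus} applies.
Otherwise the common level sets of the units do not have dimension three.
The variety is then not one of the exceptions in the theorem of Feller and van Santen stated in the introduction, and all of its lines are equivalent.
This proves the second theorem. \qed

\begin{thebibliography}{CMR}

\bibitem[AF]{AF} D.~Altschuler and L.~Freidel, \emph{Vassiliev knot invariants and Chern--Simons perturbation theory to all orders}, Comm. Math. Phys. 187 (1997).

\bibitem[AS]{AS} S.~Axelrod and I.~M.~Singer, \emph{Chern--Simons perturbation theory II}, J. Differential Geom. 39 (1994).

\bibitem[AT]{AT} A.~Alekseev and C.~Torossian, \emph{The Kashiwara--Vergne conjecture and Drinfeld's associators}, Ann. of Math. 175 (2012).

\bibitem[Bo]{Bo} R.~Bott, \emph{Configuration spaces and imbedding invariants}, Turkish J. Math. 20 (1996).

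\bibitem[BT]{BT} R.~Bott and C.~Taubes, \emph{On the self-linking of knots}, J. Math. Phys. 35 (1994).

\bibitem[BvS]{BvS} J.~Blanc and I.~van Santen, \emph{Embeddings of affine spaces into quadrics}, arXiv:1702.00779.

\bibitem[CMR]{CMR} A.~S.~Cattaneo, P.~Mnev, and N.~Reshetikhin, \emph{Perturbative quantum gauge theories on manifolds with boundary}, Comm. Math. Phys. 357 (2018).

\bibitem[CR]{CR} A.~S.~Cattaneo and C.~A.~Rossi, \emph{Wilson surfaces and higher dimensional knot invariants}, Comm. Math. Phys. 256 (2005).

\bibitem[FD]{FD} A.~S.~Frolov and I.~S.~Dorofeev, \emph{On the motivic approach to the Abhyankar rectifiability problem and concrete rectifications}, arXiv:2610.38474.

\bibitem[FvS]{FvS} P.~Feller and I.~van Santen, \emph{Uniqueness of embeddings of the affine line into algebraic groups}, J. Algebraic Geom. 28 (2019).

\bibitem[Ko]{Ko} M.~Kontsevich, \emph{Feynman diagrams and low-dimensional topology}, First European Congress of Mathematics, Vol.~II, Birkh\"auser, 1994.

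\bibitem[KT]{KT} G.~Kuperberg and D.~P.~Thurston, \emph{Perturbative 3-manifold invariants by cut-and-paste topology}, arXiv:math/9912167.

\bibitem[Mn]{Mn} P.~Mnev, \emph{Notes on simplicial BF theory}, Mosc. Math. J. 9 (2009).

\bibitem[Mu]{Mu} D.~Mumford, \emph{Rational equivalence of 0-cycles on surfaces}, J. Math. Kyoto Univ. 9 (1969).

\bibitem[Sh]{Sh} A.~R.~Shastri, \emph{Polynomial representations of knots}, Tohoku Math. J. 44 (1992).

\bibitem[St]{St} I.~Stampfli, \emph{Algebraic embeddings of $\CC$ into $\SL_n(\CC)$}, Transform. Groups 22 (2017).

\bibitem[SW]{SW} K.~Sakai and T.~Watanabe, \emph{1-loop graphs and configuration space integral for embedding spaces}, Math. Proc. Cambridge Philos. Soc. 152 (2012).

\bibitem[WW]{WW} M.~Wendt and T.~Wittich, \emph{Algebraic knots and their universal $K^{MW}_2$-coverings}, arXiv:2607.17716.

\bibitem[ZC]{ZC} \emph{Zero-cycles and inequivalent embeddings of smooth affine varieties into affine space}, arXiv:2612.48752.

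\end{thebibliography}

\end{document}
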